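# Group isomorphism requires logarithmic Weisfeiler–Leman dimension and quasipolynomial choiceless time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weisfeiler–Leman dimension of groups of order at most $N$ is $\Theta(\log N)$, settling a question of Brachter and Schweitzer. We also prove that every choiceless algorithm with counting for group isomorphism has cost $N^{\Omega(\log N/(\log\log N)^8)}$. This nearly matches generator enumeration, and it shows that Choiceless Polynomial Time fails to capture polynomial time already on $p$-groups of class 2. Analogous bounds hold for central quasigroups and strongly regular graphs.

## 1. Introduction

Groups are given by their multiplication tables. Generator enumeration tests isomorphism of groups of order $N$ in time $N^{\log_2N+O(1)}$ [Mil]. Qiao and Zhang recently gave a polynomial-time algorithm [QZ]. We study what algorithms can do if they respect the symmetries of their input.

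**Weisfeiler–Leman.** Brachter and Schweitzer [BS] adapted the $k$-dimensional Weisfeiler–Leman algorithm ($k$-WL) to groups and asked whether bounded dimension identifies all finite groups. Dimension $O(\log N)$ always suffices, and bounded dimension suffices for many classes [BS, GL, JLVW]. Johnson, Levet, Vojtěchovský and Widholm [JLVW] record as open whether $o(\log N)$ suffices in general.

To my knowledge, no nonconstant lower bound was known. Logarithmic bounds were known for two weaker tests: count-free WL [GL] and subgroup profiles [Wil]. In a different model, depth-2 circuits for the problem need size $N^{\Omega(\log N)}$ [GKL].

**Choiceless computation.** Choiceless Polynomial Time with counting (CPT), due to Blass, Gurevich and Shelah [BGS], is a much stronger model. Its algorithms may count and build arbitrary nested sets, but may not make arbitrary choices. It contains fixed-point logic with counting, has the power of Deep Weisfeiler–Leman [GSW], and solves the Cai–Fürer–Immerman problem over ordered base graphs [CFI, DRR].

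Blass, Gurevich and Shelah conjectured that CPT does not capture polynomial time. The published lower bounds that I know concern restricted programs [DRR, Pag] or function problems [Ros]. I also recall a 2026 announcement by OpenAI of a proof of the conjecture for general structures, using linear equations over $\mathbb F_3$ and class-2 automorphism groups. I have not been able to consult it, and nothing below depends on it. I claim no priority for the separation on general structures or for the use of commutators in Lemma 13.

### Results

**Theorem 1.** There is an absolute constant $c>0$ with the following property. For every prime $p$ and all sufficiently large $\ell$, there are two non-isomorphic groups of order $p^\ell$ that $k$-WL does not distinguish for any $k\le c\ell$. They have class 2 and exponent $p$ (exponent 4 if $p=2$).

This holds for both Versions I and II of WL in [BS, JLVW]. Hence the largest WL dimension of a group of order at most $N$ is $\Theta(\log N)$.

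**Theorem 2.** Fix a prime $p$. There are explicit non-isomorphic $p$-groups $G_j,G_j'$ of class 2 and equal order $N=N_j\to\infty$ with the following property. For every choiceless program $\Pi$ with counting there is $c>0$ such that, for all large $j$, if $\Pi$ halts on $G_j$ with cost at most
$$N^{c\log N/(\log\log N)^8},$$
then it gives the same answer on $G_j'$. The same holds for the inputs $(G_j,G_j)$ and $(G_j,G_j')$.

Generator enumeration can be done choicelessly at cost $N^{O(\log N)}$: form all sets of at most $\log_2N$ pairs, and test whether one generates the graph of an isomorphism. So Theorem 2 is optimal up to the $\log\log N$ factors in the exponent.

**Corollary 3.** Group isomorphism is not in CPT. CPT does not capture polynomial time on $p$-groups of class 2, and therefore neither does fixed-point logic with counting.

**Theorem 4.** Central quasigroups of order $N$ can have WL dimension $\Omega(\log N)$. So can Latin square graphs on $N$ vertices, which are strongly regular. For both classes, choiceless isomorphism testing requires cost $N^{\Omega(\log N/(\log\log N)^{10})}$ for infinitely many $N$.

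### Method

The groups encode the fact that a matrix of nonzero trace is not a sum of commutators. The trace plays the role of parity in [CFI], and matrix rank plays the role of Hamming weight. A group element reveals only a low-rank part of the unknown matrices. Theorem 1 then follows from an expansion argument in the style of [BW].

For Theorem 2, the groups are given many non-commuting automorphisms. A stability theorem in the rank metric (Proposition 11) shows that every object built by a cheap choiceless computation also depends only on low-rank information. Such objects can be transferred from one group to the other. The general plan of bounding supports and then transferring computations comes from [BGS, DRR].

## 2. The construction

### 2.1 An unsolvable equation

Let $\mathbb F=\mathbb F_p$ and $V=\mathbb F^n$. Let $\Sigma\subseteq\operatorname{End}V$ be a set of $d$ matrices containing the identity $1$, with $2\le d<n-1$. Fix a matrix $\omega$ of trace 1. Put
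$$U=\{u\in V^\Sigma:u_1=0\},\qquad \mathcal M=\operatorname{Hom}(V,U).$$
An element of $\mathcal M$ is a tuple of matrices $(M_s)_{s\in\Sigma}$ with $M_1=0$. The pairing $\langle\psi,M\rangle=\sum_s\operatorname{tr}(M_s\psi_s)$ on $\mathcal M$ is nondegenerate. For $M\in\mathcal M$ and $Z\in\operatorname{End}V$, define
$$\delta M=\sum_s(M_ss-sM_s),\qquad \partial Z=(sZ-Zs)_{s\in\Sigma}\in\mathcal M.$$
Then $\langle\partial Z,M\rangle=\operatorname{tr}((\delta M)Z)$. Taking traces shows that $\delta M=\omega$ has no solution.

For a subspace $S\le V$, let $\mathcal M_S$ consist of the tuples whose entries all have image in $S$. Then $\mathcal M_{S+S'}=\mathcal M_S+\mathcal M_{S'}$. Also, $M$ is orthogonal to $\mathcal M_S$ exactly when $M|_S=0$.

Call $M$ a *solution on $S$* if $(\delta M)v=\omega v$ for every $v$ with $\Sigma v\subseteq S$.

**Lemma 5.** Suppose $\langle\partial Z,M\rangle=\operatorname{tr}(\omega Z)$ for every rank-one $Z$ with $\partial Z\in\mathcal M_S$. Then $M$ is a solution on $S$.

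*Proof.* Let $\Sigma v\subseteq S$, let $f\in V^*$, and put $Z=vf$. Then $\partial Z\in\mathcal M_S$, so $f((\delta M-\omega)v)=\operatorname{tr}((\delta M-\omega)Z)=0$. ∎

A *square* is a quadruple $q=(s,t,s',t')\in\Sigma^4$ with $st=s't'$. For $\psi\in\mathcal M$, put
$$(\partial'\psi)_q=s\psi_t+\psi_st-s'\psi_{t'}-\psi_{s'}t'.$$
Since $s(tZ-Zt)+(sZ-Zs)t=stZ-Zst$, we have $\partial'\partial=0$.

Let $\iota_s:V\to U$ be the inclusion of coordinate $s$, with $\iota_1=0$. For $Y\in\operatorname{End}V$, define
$$M^q(Y)=\iota_tYs+\iota_stY-\iota_{t'}Ys'-\iota_{s'}t'Y\in\mathcal M.$$
Then
$$\langle\psi,M^q(Y)\rangle=\operatorname{tr}\big(Y(\partial'\psi)_q\big).\tag{1}$$

### 2.2 The groups

Write $\Sigma\Sigma=\{st:s,t\in\Sigma\}$. Let
$$E=\big(V\oplus V^{\Sigma\Sigma}\oplus U^\Sigma\big)\oplus\big(V\oplus V^\Sigma\oplus U\oplus V\big).$$
Write its elements as $e=(v,\xi,u;\,v',\xi',u',w)$, where $u=(u^t)_{t\in\Sigma}$ and $u^t=(u^t_s)_{s\in\Sigma}\in U$. For $\theta\in\{0,\omega\}$, define $d+1$ operators on $E$:
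$$\tau_t(e)=\big(0,0,0;\ tv,\ (\xi_{st})_{s\in\Sigma},\ u^t,\ 0\big)\qquad(t\in\Sigma),$$
$$\tau_*^\theta(e)=\Big(0,0,0;\ 0,0,0,\ \sum_s(u^s_s-su^1_s)-\theta v\Big).$$
The product of any two of them is zero. Let $E_\theta$ denote $E$ as a module for these operators.

For $\lambda\in T=\mathbb F^{\Sigma\cup\{*\}}$, let $\tau^\theta(\lambda)$ be the corresponding linear combination of the operators. Define the group $G_\theta=E\rtimes T$ by
$$(e,\lambda)(e',\lambda')=(e+e'+\tau^\theta(\lambda)e',\ \lambda+\lambda').$$
It has class 2. Since $(e,\lambda)^k=(ke+\binom k2\tau^\theta(\lambda)e,\,k\lambda)$, its exponent is $p$ for odd $p$, and 4 for $p=2$. Counting coordinates gives
$$d^2n\le\log_p|G_\theta|\le4d^2n.\tag{2}$$

**Lemma 6.** We have $\dim\operatorname{End}(E_\omega)<\dim\operatorname{End}(E_0)$, where End denotes module endomorphisms. The subgroup $E$ consists exactly of the elements of $G_\theta$ with at most $p^{d+1}$ conjugates. Consequently $G_0\not\cong G_\omega$.

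*Proof.* Let $P$ be the submodule defined by $v=v'=0$, and let $Q=\{(v,v')\}$ be the quotient. Neither module depends on $\theta$, and $E_0=P\oplus Q$.

Suppose $E_\omega\to Q$ had a module section $\sigma$. Define $Mv'$ to be the $u'$-coordinate of $\sigma(0,v')$. The equation $\tau_t\sigma(v,0)=\sigma(0,tv)$ shows that $\sigma(v,0)$ has coordinates $u^t=Mtv$. Then $\tau_*^\omega\sigma(v,0)=0$ gives $\delta M=\omega$, which is impossible.

So the identity of $Q$ does not lift to $E_\omega$. Writing $\hom$ for $\dim\operatorname{Hom}$, left exactness gives
$$\begin{aligned}
\hom(E_\omega,E_\omega)&\le\hom(Q,E_\omega)+\hom(P,E_\omega)\\
&<\hom(Q,P)+\hom(Q,Q)+\hom(P,P)+\hom(P,Q)=\hom(E_0,E_0).
\end{aligned}$$

Elements of the abelian subgroup $E$ have at most $|T|=p^{d+1}$ conjugates. If $\lambda\ne0$, varying $u$ shows that $\tau^\theta(\lambda)$ has rank at least $n$. So $(e,\lambda)$ has at least $p^n>p^{d+1}$ conjugates.

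Finally, $\operatorname{End}(E_\theta)$ is the algebra of endomorphisms of $E$ that commute with conjugation by $G_\theta$. Its dimension is therefore an invariant of the group. ∎

### 2.3 Twisted pairs

A *twisted pair of locality $D\ge1$* consists of relational structures $\mathfrak A_0,\mathfrak A_\omega$ on the same finite set $A$, with relations of arity at most 3. It comes with an action of $(\mathcal M,+)$ on $A$, written $M\cdot a$, and subspaces $S_a\le V$ of dimension at most $D$ for $a\in A$. We require:

- **(T1)** $S_{M\cdot a}=S_a$, and $M\cdot a=a$ if and only if $M|_{S_a}=0$.
- **(T2)** If $M$ is a solution on $S$, then $a\mapsto M\cdot a$ is an isomorphism from the substructure of $\mathfrak A_0$ on $\{a:S_a\subseteq S\}$ to the substructure of $\mathfrak A_\omega$ on that set.
- **(T3)** For every square $q$, there are homomorphisms $\alpha\mapsto g_\alpha$ and $\beta\mapsto h_\beta$ from $(\operatorname{End}V,+)$ to $\operatorname{Aut}\mathfrak A_0$ such that $h_\beta g_\alpha h_\beta^{-1}g_\alpha^{-1}$ acts as $M^q(\beta\alpha)$.

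**Lemma 7.** The groups $G_0,G_\omega$ form a twisted pair of locality $d+1$. The sets in (T2) are subgroups.

*Proof.* All maps below are linear on $E$ and fix the $T$-coordinate. Let $M$ act by adding $Mtv$ to each $u^t$ and $Mv'$ to $u'$. For $a=(e,\lambda)$, put $S_a=S_e=\operatorname{span}(\Sigma v\cup\{v'\})$. This gives (T1).

The action of $M$ commutes with every $\tau_t$. The vector $\tau_*^\omega(M\cdot e)-M\cdot\tau_*^0(e)$ has last coordinate $(\delta M-\omega)v$ and is zero elsewhere. Moreover, $\{e:S_e\subseteq S\}$ is an $\mathcal M$-invariant submodule. This proves (T2) and the subgroup assertion.

For (T3), let $g_\alpha$ add $\alpha iv$ to $\xi_i$ for $i\in\Sigma\Sigma$, and add $\alpha iv'$ to $\xi'_i$ for $i\in\Sigma$. It commutes with all the operators $\tau$.

Given $q=(s,t,s',t')$ and $\beta$, define $B:V^\Sigma\to U$ by
$$B(y)=\iota_t\beta y_s+\iota_st\beta y_1-\iota_{t'}\beta y_{s'}-\iota_{s'}t'\beta y_1.$$
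Let $h_\beta$ add $B(\xi')$ to $u'$, and add $B((\xi_{li})_{l\in\Sigma})$ to $u^i$ for each $i\in\Sigma$. By construction it commutes with each $\tau_i$, $i\in\Sigma$. The first two terms of $B$ change $\sum_i(u^i_i-iu^1_i)$ by
$$(\beta\xi_{st}-t\beta\xi_s)+(t\beta\xi_s-st\beta\xi_1)=\beta\xi_{st}-st\beta\xi_1.$$
This also holds if $s$ or $t$ equals 1, since the corresponding bracket then vanishes. The last two terms of $B$ cancel this change, because $st=s't'$. So $h_\beta$ commutes with $\tau_*^0$ too.

Write $g_\alpha=1+X$ and $h_\beta=1+Y$. Then $X^2=Y^2=XY=0$, so the commutator is $1+YX$. Since $B((\alpha lv)_{l\in\Sigma})=M^q(\beta\alpha)v$ for all $v$, this is the action of $M^q(\beta\alpha)$. ∎

## 3. The Weisfeiler–Leman lower bound

We use the bijective pebble game [Hel, BS]. In each round Spoiler picks up a pebble pair, Duplicator chooses a bijection, and Spoiler places the pair on an element and its image. Duplicator must keep the pebbled map a partial isomorphism. In Version II for groups, the map must extend to an isomorphism of the generated subgroups. If she can do this forever with $k+1$ pebble pairs, then $k$-WL does not distinguish the structures.

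For large $n$, choose $\Sigma$ with $d\le13$ such that
$$\dim\sum_{s\in\Sigma}sY\ge\tfrac32\dim Y\quad\text{for all }Y\le V\text{ with }\dim Y\le n/2.\tag{3}$$
Such *dimension expanders* exist by a standard argument. Take the identity and twelve uniformly random matrices. For $1\le y\le n/2$, there are at most $p^{5yn/2}$ pairs $Y\le Y'$ of dimensions $y$ and $\lfloor3y/2\rfloor$. All twelve matrices map $Y$ into $Y'$ with probability at most $p^{-12yn/4}$. So (3) fails with probability at most $\sum_{y\ge1}p^{-yn/2}<1$. Explicit examples, with other constants, are given in [BY].

**Proposition 8.** Suppose (3) holds. On a twisted pair of locality $D$, Duplicator wins with $m$ pebble pairs whenever $mD\le n/8$. On $G_0,G_\omega$ she also wins Version II.

*Proof.* Let $\dim S\le n/8$. Suppose $\operatorname{rk}Z\le n/2$ and $\partial Z\in\mathcal M_S$. Then $s(\operatorname{im}Z)\subseteq\operatorname{im}Z+S$ for all $s$, so (3) gives $\operatorname{rk}Z\le2\dim S\le n/4$. Therefore
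$$\mathcal Z_S=\{Z:\operatorname{rk}Z\le n/4,\ \partial Z\in\mathcal M_S\}$$
is closed under addition, and hence is a vector space. The case $S=0$ shows that $\partial$ is injective on it.

Call $M$ *good for $S$* if $\langle\partial Z,M\rangle=\operatorname{tr}(\omega Z)$ for all $Z\in\mathcal Z_S$. Goodness passes to subspaces of $S$, and $M=0$ is good for $S=0$. By Lemma 5, a good $M$ is a solution on $S$.

Let $M$ be good for $S$, and let $S\le S'$ with $\dim S'\le n/8$. Consider the linear functionals $\langle\cdot,M\rangle$ on $\mathcal M_S$ and $\partial Z\mapsto\operatorname{tr}(\omega Z)$ on $\partial\mathcal Z_{S'}$. They agree on the intersection of their domains, which is $\partial\mathcal Z_S$. A common extension gives an $M'$ that is good for $S'$ and satisfies $M'|_S=M|_S$.

Duplicator maintains the following invariant: the pebbled map is $a\mapsto M\cdot a$, where $M$ is good for the sum $S$ of the spaces $S_a$ over pebbled elements $a$. Picking up a pebble pair preserves this.

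To move, she chooses for each subspace $Y$ of dimension at most $D$ some $M^Y$ that is good for $S+Y$ and agrees with $M$ on $S$. She plays $a\mapsto M^{S_a}\cdot a$. By (T1), this permutes each set $\{a:S_a=Y\}$, so it is a bijection. By (T1) again, the invariant holds after Spoiler's move. Now (T2) and Lemma 7 give the winning conditions. ∎

**Proof of Theorem 1.** Take $n=\lfloor\ell/676\rfloor$. By (2), the common order of $G_0$ and $G_\omega$ is at most $p^\ell$. They are non-isomorphic by Lemma 6, and Duplicator wins with $\lfloor n/112\rfloor$ pebble pairs.

Multiply both by the same elementary abelian group to reach order $p^\ell$. Duplicator plays the identity on the new factor. The products remain non-isomorphic by the Remak–Krull–Schmidt theorem. ∎

## 4. Stability in the rank metric

For Theorem 2 we need a set $\Sigma$ with many squares. In this section and the next, let
$$n=2^j,\qquad V=(\mathbb F^2)^{\otimes j},\qquad H=\mathrm{GL}_2(\mathbb F)^j.$$
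Let $\Sigma$ be the set of operators $1\otimes\cdots\otimes g\otimes\cdots\otimes1$ with $g\in\mathrm{GL}_2(\mathbb F)$ in one position. Then $j<d\le p^4j$.

The group $\mathrm{GL}_2(\mathbb F)$ spans the $2\times2$ matrices, so the operators of $H$ span $\operatorname{End}V$. Thus $V$ is irreducible, and $\ker\partial$ consists of the scalars.

On subspaces we use the metric
$$\operatorname{dist}(W,W')=\dim W+\dim W'-2\dim(W\cap W').$$
For fixed $W_0$, the function $f(W)=\dim(W\cap W_0)$ is supermodular:
$$f(W+W')+f(W\cap W')\ge f(W)+f(W').$$
Hence $\operatorname{dist}(\cdot,W_0)$ is submodular, meaning that it satisfies the reverse inequality.

The first lemma is a standard semistability argument. For almost invariant subspaces of exact group actions, see [KP]. The second lemma handles approximate actions.

**Lemma 9.** Suppose $S\le V$ and $\dim S-\dim(S\cap hS)\le\eta$ for all $h\in H$. Then $\min(\dim S,\operatorname{codim}S)\le2\eta$.

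*Proof.* The function $f(W)=\mathbb E_h\dim(W\cap hS)-\dim W\dim S/n$ is supermodular and $H$-invariant. Its maximizers are closed under sums. So the largest maximizer is $H$-invariant, and equals $0$ or $V$. Since $f(0)=f(V)=0$, we get $f(S)\le0$. This gives $\dim S\cdot\operatorname{codim}S\le\eta n$. ∎

**Lemma 10.** Let $\sigma:H\to\mathrm{GL}(V\oplus V)$ be a map with $\operatorname{rk}(\sigma(g)\sigma(h)-\sigma(gh))\le\kappa$ for all $g,h$. Let $W_0$ be an $n$-dimensional subspace with $\operatorname{dist}(W_0,\sigma(h)W_0)\le\Delta$ for all $h$. Then there is a subspace $W$ with $\operatorname{dist}(W,W_0)\le3\Delta$ and
$$\dim W-\dim(W\cap\sigma(g)W)\le\sqrt{2\kappa n}\quad\text{for all }g\in H.$$

*Proof.* Put
$$F(W)=\mathbb E_h\operatorname{dist}(W,\sigma(h)W_0),\qquad\Phi(W)=F(W)-\frac{(\dim W-n)^2}{2n}.$$
Since $|\dim W-n|\le\min(n,F(W))$, we have $\Phi\ge F/2$. Let $W$ minimize $\Phi$. Then $F(W)\le2\Phi(W_0)\le2\Delta$, so the triangle inequality gives $\operatorname{dist}(W,W_0)\le3\Delta$.

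Fix $g$. Put $W'=\sigma(g)W$ and $\eta=\dim W-\dim(W\cap W')$. For every $h$, the spaces $\sigma(g)\sigma(h)W_0$ and $\sigma(gh)W_0$ are at distance at most $2\kappa$. Hence $F(W')\le F(W)+2\kappa$.

The spaces $W+W'$ and $W\cap W'$ have dimensions $\dim W\pm\eta$. Minimality of $W$ and submodularity of $F$ give
$$2\Phi(W)\le\Phi(W+W')+\Phi(W\cap W')\le2\Phi(W)+2\kappa-\eta^2/n.$$
Thus $\eta^2\le2\kappa n$. ∎

For a tuple of matrices, let $\|\cdot\|$ be the largest rank of an entry. Put $r_0=n/(100j)$.

**Proposition 11.** If $\psi\in\mathcal M$ and $\|\psi\|\le r_0$, then there is a matrix $Z$ with $\operatorname{rk}Z\le n/10$ and
$$\|\psi-\partial Z\|\le8j\sqrt{n\,\|\partial'\psi\|}.$$

*Proof.* Put $k=\|\partial'\psi\|$. For $s\in\Sigma$, define an invertible operator on $V\oplus V$ by $\hat s(u,v)=(su+\psi_sv,\,sv)$. Then $\hat1=1$, and $\operatorname{rk}(\hat s\hat t-\hat s'\hat t')\le k$ for every square $(s,t,s',t')$.

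For $h\in H$, let $h_1,\dots,h_j\in\Sigma$ be the operators of its components, and put $\sigma(h)=\hat h_1\cdots\hat h_j$. One passes from $\sigma(g)\sigma(h)$ to $\sigma(gh)$ by $\binom j2$ swaps and $j$ mergers of adjacent factors. Each step uses one square, so it changes the product by a matrix of rank at most $k$. We may therefore take $\kappa=j^2k$.

The matrix $\sigma(h)$ is block triangular. Both diagonal blocks are the operator of $h$, and the corner block has rank at most $jr_0=n/100$. Apply Lemma 10 with $W_0=0\oplus V$ and $\Delta=n/50$. It gives $W$ with $\operatorname{dist}(W,W_0)\le3n/50$ and
$$\dim W-\dim(W\cap\sigma(h)W)\le\eta:=j\sqrt{2kn}\quad\text{for all }h.$$

Let $P=\{u:(u,0)\in W\}$, and let $Q$ be the projection of $W$ to the second coordinate. Both $\dim P$ and $\operatorname{codim}Q$ are at most $3n/50$. Moreover,
$$\dim W=\dim P+\dim Q,\qquad\dim(W\cap\sigma(h)W)\le\dim(P\cap hP)+\dim(Q\cap hQ).$$
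So Lemma 9 applies to both $P$ and $Q$. It gives $\dim P\le2\eta$ and $\operatorname{codim}Q\le2\eta$.

Choose a linear map $Z$ such that $(-Zv,v)\in W$ for all $v\in Q$, and $Zv=0$ whenever $(0,v)\in W$. Then $\operatorname{rk}Z\le3n/50$.

Fix $s\in\Sigma$, and note that $\hat s$ is a value of $\sigma$. The vectors $v\in Q$ with $\hat s(-Zv,v)\in W$ form a subspace of codimension at most $\eta$ in $Q$, hence at most $3\eta$ in $V$. For such $v$, both $(-sZv+\psi_sv,\,sv)$ and $(-Zsv,\,sv)$ lie in $W$. Subtracting gives $(\psi-\partial Z)_sv\in P$. Therefore $\operatorname{rk}(\psi-\partial Z)_s\le5\eta\le8j\sqrt{kn}$. ∎

In particular, if $\partial'\psi=0$ and $\|\psi\|\le r_0$, then $\psi=\partial Z$ with $\operatorname{rk}Z\le n/10$. This $Z$ is unique, because nonzero elements of $\ker\partial$ have rank $n$. For such $\psi$, define
$$\phi(\psi)=\operatorname{tr}(\omega Z).$$
The same rank argument shows that
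$$\phi(\psi+\psi')=\phi(\psi)+\phi(\psi')\quad\text{whenever all three terms are defined.}\tag{4}$$

## 5. The choiceless lower bound

### 5.1 The model

We use the standard formulation by set-theoretic terms [Ros, GG]. The elements of the input structure are *atoms*. An *object* is an atom or a hereditarily finite set over the atoms.

Terms are built from variables, the constants $\emptyset$ and $\mathrm{Atoms}$, and these operations:

- unordered pair and union;
- $\mathrm{Unique}$, which returns the element of a singleton, and $\emptyset$ otherwise;
- $\mathrm{Card}$, which returns the cardinality of a set as a von Neumann ordinal, and $\emptyset$ on atoms;
- comprehension, $\{t(\bar x,y):y\in t_0(\bar x),\ \varphi(\bar x,y)\}$.

Formulas $\varphi$ are Boolean combinations of equalities, memberships and input relations applied to terms. Input relations are false on non-atoms.

A program consists of a step term, a halting formula and an output formula. Starting from the state $\emptyset$, it applies the step term until the halting formula holds. It then evaluates the output formula.

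An object is *active* if it is an atom, a value of a subterm evaluated during the run, or a hereditary member of such a value. The *cost* is the number of steps plus the number of active objects. CPT consists of the queries decidable at polynomial cost. Counting only the states and their hereditary members changes the cost only polynomially, which does not affect our theorems.

The set of active objects is transitive and invariant under the automorphisms of the input.

**Proposition 12.** Let $\Sigma$ be as in Section 4, and let $\mathfrak A_0,\mathfrak A_\omega$ be a twisted pair of locality $D$. Let $\Pi$ be a program with $m\ge1$ variables, with bound variables renamed apart. Put
$$R=\frac{r_0}{10},\qquad r=\frac R{m+2}=\frac n{1000(m+2)j},$$
and assume $D\le r$. If $\Pi$ halts on $\mathfrak A_0$ with at most $p^{r^2/(128j^2)}$ active objects, then it halts on $\mathfrak A_\omega$ with the same answer.

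Sections 5.2–5.5 prove this proposition, and assume its hypotheses.

### 5.2 Active objects have low-rank supports

Let $K\le\mathcal M$ be the span of all $M^q(Y)$. By (T3), $K$ acts by automorphisms of $\mathfrak A_0$.

Each $\psi\in\mathcal M$ defines a functional $\bar\psi=\langle\psi,\cdot\rangle|_K$, and every element of the dual $K^*$ arises this way. By (1), $\bar\psi=0$ if and only if $\partial'\psi=0$. For $\chi\in K^*$, put
$$\|\chi\|=\min\{\|\psi\|:\bar\psi=\chi\}.$$
The *width* of a subspace $L\le K^*$ is $\max_{\chi\in L}\|\chi\|$. Width is subadditive under sums of subspaces.

For an object $x$, let $K_x$ be its stabilizer in $K$, and let $L_x\le K^*$ be the annihilator of $K_x$. Since $K$ is abelian, $L_{gx}=L_x$ for $g\in K$. For an atom $a$, (T1) gives
$$L_a=\{\bar\psi:\psi\in\mathcal M_{S_a}\}.\tag{5}$$
Call $x$ *small* if $L_y$ has width at most $r$ for $y=x$ and for every hereditary member $y$ of $x$.

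**Lemma 13.** Every object that is active in the run on $\mathfrak A_0$ is small.

*Proof.* Let $x$ be active, let $\bar\psi\in L_x$, and let $q$ be a square. By the orbit–stabilizer theorem, the subspaces $\{\alpha:g_\alpha x=x\}$ and $\{\beta:h_\beta x=x\}$ each have codimension at most $r^2/(128j^2)$.

For $\alpha$ and $\beta$ in these subspaces, the commutator $M^q(\beta\alpha)$ fixes $x$. By (1), the bilinear form
$$(\alpha,\beta)\mapsto\operatorname{tr}\big(\beta\alpha(\partial'\psi)_q\big)$$
vanishes on the product of the two subspaces. Its rank is $n\operatorname{rk}(\partial'\psi)_q$, and is at most the sum of the two codimensions. Thus
$$8j\sqrt{n\,\|\partial'\psi\|}\le r\quad\text{whenever }\bar\psi\in L_x.\tag{6}$$

It follows that $L_x'=\{\chi\in L_x:\|\chi\|\le r\}$ is a subspace. Indeed, a sum of two of its elements has the form $\bar\psi$ with $\|\psi\|\le2r\le r_0$. Proposition 11 and (6) give $Z$ with $\|\psi-\partial Z\|\le r$, and $\psi-\partial Z$ defines the same functional on $K$.

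We show $L_x'=L_x$ by induction on membership. For atoms, use (5) and $D\le r$. For a set $x$, we claim that
$$L_x=\sum_{y\in x}(L_x\cap L_y).$$
Suppose $g\in K$ annihilates the right side. Then $g\in K_x+K_y$ for every $y\in x$, so $gy\in x$ for every $y\in x$. Hence $g\in K_x$, which proves the claim. By induction, every summand lies in $L_x'$. ∎

### 5.3 Gauges

Call a subspace $L\le K^*$ *narrow* if its width is at most $R$. For each $\chi$ with $\|\chi\|\le R$, choose a representative $\tilde\chi\in\mathcal M$ with $\|\tilde\chi\|\le R$. Make the choices so that $\widetilde{\lambda\chi}=\lambda\tilde\chi$ for $\lambda\in\mathbb F$.

For $\chi,\chi'$ in a narrow subspace, put
$$c(\chi,\chi')=\phi\big(\tilde\chi+\tilde\chi'-\widetilde{\chi+\chi'}\big).$$
A *gauge* on a narrow $L$ is a function $\mu:L\to\mathbb F$ satisfying
$$\mu(\chi)+\mu(\chi')-\mu(\chi+\chi')=c(\chi,\chi').$$
We regard elements $g\in K$ as linear functionals on $K^*$. Then $\mu+g$ is again a gauge.

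**Lemma 14.**

1. Gauges on a narrow $L$ exist, and any two differ by a linear functional.
2. Every gauge extends to any larger narrow subspace. If $L+L'$ is narrow, gauges on $L$ and $L'$ that agree on $L\cap L'$ have a common extension to $L+L'$.
3. Let $\mu$ be a gauge on $L$. Suppose $\dim S\le R$ and $\bar\psi\in L$ for all $\psi\in\mathcal M_S$. Then there is $M\in\mathcal M$ such that
$$\langle\psi,M\rangle=\mu(\chi)+\phi(\psi-\tilde\chi)\quad\text{for all }\psi\in\mathcal M_S,\text{ where }\chi=\bar\psi.\tag{7}$$
This condition determines $M|_S$, and $M$ is a solution on $S$.

*Proof.* All arguments of $\phi$ in this proof have norm at most $7R\le r_0$, so (4) applies.

The function $c$ is symmetric. So is the following function of three arguments:
$$c(\chi,\chi')+c(\chi+\chi',\chi'')=\phi\big(\tilde\chi+\tilde\chi'+\tilde\chi''-\widetilde{\chi+\chi'+\chi''}\big).$$
Hence
$$(\chi,b)+(\chi',b')=(\chi+\chi',\,b+b'+c(\chi,\chi'))$$
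makes $L\times\mathbb F$ an abelian group. It has exponent $p$, because $c$ vanishes on pairs from a common line. Choose a homomorphism $f$ from this group to $\mathbb F$ with $f(0,b)=b$. Then $\mu(\chi)=f(\chi,0)$ is a gauge. The difference of two gauges is additive, which proves part 1.

For part 2, subtract a fixed gauge on the larger space. The assertions then become the corresponding facts about linear functionals.

For part 3, add the right sides of (7) for $\psi$ and $\psi'$. The gauge identity and (4) turn the sum into
$$\mu(\chi+\chi')+\phi\big(\psi+\psi'-\widetilde{\chi+\chi'}\big).$$
So the right side of (7) is linear in $\psi$. Therefore $M$ exists and $M|_S$ is determined.

If $Z$ has rank one and $\partial Z\in\mathcal M_S$, then (7) gives $\langle\partial Z,M\rangle=\mu(0)+\phi(\partial Z)=\operatorname{tr}(\omega Z)$. Now apply Lemma 5. ∎

### 5.4 Transferring objects

Let $x$ be small, and let $\mu$ be a gauge whose domain contains $L_x$. We define an object $x^\mu$ recursively.

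For an atom $a$, put $a^\mu=M\cdot a$, where $M$ satisfies (7) with $S=S_a$. This is well defined by (5), Lemma 14 and (T1). For a set $x$, put
$$x^\mu=\{y^\nu:\ y\in x,\ \nu\text{ a gauge on }L_y\text{ that agrees with }\mu\text{ on }L_x\cap L_y\}.$$
The result depends only on $\mu|_{L_x}$. Atoms go to atoms and sets go to sets. Sets built without atoms, including ordinals, are unchanged.

For $g\in K$ we have
$$(gx)^\mu=x^{\mu+g}=g(x^\mu).\tag{8}$$
For atoms, this holds because adding $g$ to $\mu$ adds $g$ to $M$ in (7). For sets, it follows by induction.

Now let $\mu$ be a gauge on $L$. For each narrow $L'$, choose a gauge $\nu_{L'}$ on $L'$ that agrees with $\mu$ on $L\cap L'$. Define a map on small objects by
$$F(y)=y^{\nu_{L_y}}.$$
Thus $F(y)=y^\mu$ whenever $L_y\subseteq L$.

**Lemma 15.** If $x$ is a small set with $L_x\subseteq L$, then $x^\mu=\{F(y):y\in x\}$. Moreover, $F$ is injective.

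*Proof.* Each $F(y)$ with $y\in x$ lies in $x^\mu$ by definition. Conversely, take $y^\nu\in x^\mu$ as in the definition. The linear functional $\nu-\nu_{L_y}$ vanishes on $L_x\cap L_y$. So it extends to a functional on $K^*$ that vanishes on $L_x$, that is, to an element $g\in K_x$. By (8), $y^\nu=F(gy)$, and $gy\in x$. This proves the first assertion.

For injectivity, repeat the construction with $-\phi$ in place of $\phi$. Its gauges are the functions $-\mu$, and both (8) and the first assertion hold for it. Write $x\mapsto x^{[-\mu]}$ for this reverse transfer. We prove by induction on $x$, for all gauges $\mu$ defined on $L_x$, that
$$x^\mu\text{ is small},\qquad L_{x^\mu}=L_x,\qquad(x^\mu)^{[-\mu]}=x.\tag{9}$$

For atoms, the reverse transfer applies $-M$, so (9) follows from (T1).

Let $x$ be a set. By (8), $L_{x^\mu}\subseteq L_x$. Together with the induction hypothesis, this shows that $x^\mu$ is small. Apply the first assertion in both directions, using the gauges $-\nu_{L'}$ for the reverse transfer. Since $L_{F(y)}=L_y$ for $y\in x$ by induction, we get
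$$(x^\mu)^{[-\mu]}=\{F(y)^{[-\nu_{L_y}]}:y\in x\}=x.$$
Equation (8) for the reverse transfer now gives $L_x\subseteq L_{x^\mu}$. This proves (9).

By (9), the object $F(y)$ determines $L_y$, and then determines $y$. ∎

Suppose now that $L$ has width at most $R-r$, and that $x$ is a small set with $L_x\subseteq L$. The definition of $x^\mu$, Lemma 15 and Lemma 14(2) give
$$x^\mu=\{y^{\mu'}:\ y\in x,\ \mu'\text{ a gauge on }L+L_y\text{ extending }\mu\}.\tag{10}$$

### 5.5 Transferring the computation

**Proof of Proposition 12.** Suppose a term $t$ or formula $\varphi$ is evaluated during the run on $\mathfrak A_0$ under an assignment $\bar x$. The assigned objects are active, hence small. So $L=\sum_iL_{x_i}$ has width at most $mr$.

Since $K$ acts by automorphisms, any element of $K$ that fixes $\bar x$ also fixes the value $b$ of any term at $\bar x$. Thus $L_b\subseteq L$.

We show by induction on syntax that, for every gauge $\mu$ on $L$,
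$$t^{\mathfrak A_\omega}(\bar x^\mu)=\big(t^{\mathfrak A_0}(\bar x)\big)^\mu,\qquad\mathfrak A_\omega\models\varphi(\bar x^\mu)\iff\mathfrak A_0\models\varphi(\bar x).\tag{11}$$

*Basic operations.* Variables, $\emptyset$ and Boolean connectives are immediate. Lemma 15 handles equality, membership, pairs, $\mathrm{Unique}$ and $\mathrm{Card}$. It also handles $\mathrm{Atoms}$, because $F$ maps the finite set of atoms injectively into itself.

*Input relations.* If some argument is not an atom, both sides are false. Otherwise let $a_i$ be the at most three arguments, and put $S=\sum_iS_{a_i}$. Then $\dim S\le3D\le R$. By (5), $\bar\psi\in L$ for all $\psi\in\mathcal M_S$. Lemma 14(3) gives a single solution $M$ on $S$ with $a_i^\mu=M\cdot a_i$ for all $i$. Apply (T2).

*Union.* Let $b$ be the argument; the case of an atom is trivial. Applying (10) twice shows that $\bigcup b^\mu$ consists of the objects $z^{\mu''}$, where $z\in y\in b$ and $\mu''$ extends $\mu$ to $L+L_y+L_z$. This space has width at most $(m+2)r=R$. Every extension of $\mu$ to $L+L_z$ extends further to it. So, by (10), the resulting set is $(\bigcup b)^\mu$.

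*Comprehension.* Let $b$ be the value of the range term on $\mathfrak A_0$, and let $b'=\{t(\bar x,y):y\in b,\ \varphi(\bar x,y)\}$, evaluated in $\mathfrak A_0$. By induction and (10), the value of the comprehension on $\mathfrak A_\omega$ at $\bar x^\mu$ is
$$\{(t^{\mathfrak A_0}(\bar x,y))^{\mu'}:\ y\in b,\ \mathfrak A_0\models\varphi(\bar x,y),\ \mu'\text{ extends }\mu\text{ to }L+L_y\}.$$
Here $L+L_{t(\bar x,y)}\subseteq L+L_y$, and every gauge on the smaller space extends to the larger one. By (10), the displayed set is $(b')^\mu$. This proves (11).

Every state $z$ of the run on $\mathfrak A_0$ is fixed by $K$. So $L_z=0$, and this space has a unique gauge $\mu_0$. By (11) and induction on time, the states of the run on $\mathfrak A_\omega$ are the objects $z^{\mu_0}$. The two runs halt at the same step and give the same answer. ∎

### 5.6 Conclusion of the proof

**Proof of Theorem 2.** For large $j$, let $G_j$ and $G_j'$ be the groups of Section 2.2 for $\theta=0$ and $\theta=\omega$. Here $\Sigma$ is as in Section 4 and $\omega$ is a diagonal matrix unit.

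Their locality is $d+1=O(j)$, which is at most $r$ for large $j$. Proposition 12 therefore applies up to a cost of $p^{\Omega(n^2/j^4)}$, with a constant depending on $\Pi$. By (2), $\log_pN=\Theta(j^2n)$, and so $j=\Theta(\log\log N)$. Hence
$$p^{\Omega(n^2/j^4)}=N^{\Omega(\log N/(\log\log N)^8)}.$$

For inputs consisting of two groups, add a disjoint, marked copy of $G_j$ to both structures. On that copy, put $S_a=0$ and let all the maps act trivially. The result is again a twisted pair. ∎

**Proof of Corollary 3.** The first statement follows from Theorem 2 applied to pairs.

For the second, consider the following property of a group $G$. For some $j$, with corresponding value of $d$:

- $|G|=N_j$;
- the elements with at most $p^{d+1}$ conjugates form an elementary abelian subgroup $E$;
- $\dim\operatorname{End}_G(E)$ has the same value as for $G_j$.

This property is invariant under isomorphism. It is decidable in polynomial time, by constructing $G_j$ and solving linear equations. By Lemma 6, it holds for $G_j$ and fails for $G_j'$. By Theorem 2, it is not in CPT. ∎

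## 6. Quasigroups and strongly regular graphs

**Proof of Theorem 4.** We construct non-isomorphic twisted pairs in each class.

*Latin square graphs.* The Latin square graph of a group $G$ has vertex set $G\times G$. Distinct vertices $(a,b)$ and $(a',b')$ are adjacent if $a=a'$, $b=b'$ or $ab=a'b'$. Use the diagonal actions and put $S_{(a,b)}=S_a+S_b$. By Lemma 7, the graphs of $G_0$ and $G_\omega$ form a twisted pair of locality $2(d+1)$.

For $|G|\ge5$, the cliques of size $|G|$ are exactly the rows, columns and symbol classes. So the graph determines the multiplication table up to isotopy and permutation of these three roles. Permuting the roles in a group table gives an isotopic table, and isotopic groups are isomorphic [Alb]. Hence the two graphs are not isomorphic.

*Central quasigroups.* On $E^{d+1}$, let $J$ be the nilpotent block shift. Let $B_\theta$ be the block diagonal operator whose blocks are the $d+1$ operators of $E_\theta$. Both $1+J$ and $1+B_\theta$ are invertible, so
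$$x*_\theta y=(1+J)x+(1+B_\theta)y$$
defines a central quasigroup. Use the diagonal actions and put $S_{(e_i)}=\sum_iS_{e_i}$. The proof of Lemma 7 shows that these quasigroups form a twisted pair of locality $(d+1)^2$.

If two central quasigroups over the same abelian group are isomorphic, then their pairs of defining automorphisms are simultaneously conjugate [SV, Theorem 2.4]. An isomorphism here would thus give an invertible linear map $\gamma$ with $\gamma J=J\gamma$ and $\gamma B_0=B_\omega\gamma$. The first equation makes $\gamma$ block triangular with a single repeated diagonal block, which is invertible. The second makes that block a module isomorphism $E_0\to E_\omega$. This contradicts Lemma 6.

*The bounds.* In both constructions, the number $N$ of elements satisfies $n\le\log_pN=O(d^3n)$. With $\Sigma$ as in Section 3, Proposition 8 gives WL dimension $\Omega(\log N)$. With $\Sigma$ as in Section 4, apply Proposition 12 to pairs of inputs, as in the proof of Theorem 2. This gives cost at least
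$$p^{\Omega(n^2/j^4)}\ge N^{\Omega(\log N/(\log\log N)^{10})}.\qquad∎$$

It remains open whether the $\log\log N$ factors in Theorems 2 and 4 can be removed.

## References

[Alb] A. A. Albert. Quasigroups I. *Trans. Amer. Math. Soc.* 54 (1943).

[BGS] A. Blass, Y. Gurevich, S. Shelah. Choiceless polynomial time. *Ann. Pure Appl. Logic* 100 (1999). Also: On polynomial time computation over unordered structures. *J. Symbolic Logic* 67 (2002).

[BS] J. Brachter, P. Schweitzer. On the Weisfeiler–Leman dimension of finite groups. LICS 2020.

[BW] E. Ben-Sasson, A. Wigderson. Short proofs are narrow: resolution made simple. *J. ACM* 48 (2001).

[BY] J. Bourgain, A. Yehudayoff. Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders. *Geom. Funct. Anal.* 23 (2013).

[CFI] J.-Y. Cai, M. Fürer, N. Immerman. An optimal lower bound on the number of variables for graph identification. *Combinatorica* 12 (1992).

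[DRR] A. Dawar, D. Richerby, B. Rossman. Choiceless polynomial time, counting and the Cai–Fürer–Immerman graphs. *Ann. Pure Appl. Logic* 152 (2008).

[GG] E. Grädel, M. Grohe. Is polynomial time choiceless? In *Fields of Logic and Computation II*, 2015.

[GKL] J. A. Grochow, G. Kardeş, M. Levet. Group isomorphism and the polylogarithmic-time hierarchy: depth-2½ circuits and lower bounds. arXiv:2608.26257.

[GL] J. A. Grochow, M. Levet. On the parallel complexity of group isomorphism via Weisfeiler–Leman. *J. Comput. Syst. Sci.* 156 (2026), 103703.

[GSW] M. Grohe, P. Schweitzer, D. Wiebking. Deep Weisfeiler Leman. SODA 2021.

[Hel] L. Hella. Logical hierarchies in PTIME. *Inform. and Comput.* 129 (1996).

[JLVW] D. Johnson, M. Levet, P. Vojtěchovský, B. Widholm. On the parallel complexity of identifying groups and quasigroups via decompositions. arXiv, 2025; preliminary version in RAMiCS 2026.

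[KP] D. Kazhdan, A. Polishchuk. Almost invariant subspaces and operators. arXiv:2107.08085.

[Mil] G. L. Miller. On the $n^{\log n}$ isomorphism technique. STOC 1978.

[Pag] B. Pago. *Limitations of Choiceless Computation.* PhD thesis, RWTH Aachen, 2023.

[QZ] Qiao and Zhang, 2026, Theorem 9.1, as quoted in: W. Zhang, Z. Wang, J. Zhuang. On applications of polynomial-time group isomorphism algorithm. arXiv:2611.18084.

[Ros] B. Rossman. Choiceless computation and symmetry. In *Fields of Logic and Computation*, 2010.

[SV] D. Stanovský, P. Vojtěchovský. Central and medial quasigroups of small order. *Bul. Acad. Ştiinţe Repub. Mold. Mat.* (2016).

[Wil] J. B. Wilson. The threshold for subgroup profiles to agree is logarithmic. *Theory of Computing* 15 (2019).
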